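\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\Cc}{\mathcal C_c^\infty}
\newcommand{\ad}{\operatorname{ad}}

\title{Poisson integrators for the $C^0$-rigidity of iterated brackets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use Hamiltonian Poisson integrators to prove that the total uniform norm of the iterated Poisson brackets of degree $N$ is lower semicontinuous under uniform convergence, for every $N$ and on every Poisson manifold. This answers a question of Entov and Polterovich, who treated $N=2$ and $N=3$ on symplectic manifolds. The proof gives the convergence rate $\epsilon^{2/(3N-3)}$. We also show that the rate $\epsilon^{1/3}$ of the double bracket is optimal on symplectic manifolds of dimension at least four.
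\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The Poisson bracket of two functions is made of their derivatives, so one expects it to be lost under uniformly small perturbations. On a symplectic manifold, part of it survives. Cardin and Viterbo \cite{CV} proved that two smooth functions commute if they are uniform limits of functions whose bracket tends uniformly to zero. Zapolsky \cite{Zap} on surfaces, and then Entov and Polterovich \cite{EP1} in general, showed that the uniform norm of $\{F,G\}$ is lower semicontinuous under uniform convergence of $F$ and $G$. Buhovsky \cite{Buh} found the sharp rate: a perturbation of size $\epsilon$ lowers this norm by at most a constant times $\epsilon^{2/3}$. We refer to \cite{PR} for an account of this theory, and to \cite{Jok,CG} for recent $C^0$-rigidity results on Poisson manifolds.

Iterated brackets are less well understood. For a tuple of functions $F=(F_1,\dots,F_m)$, set
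\[
Q_N(F)=\sum_{p}\|p(F)\|,
\]
where $\|\cdot\|$ is the uniform norm and $p$ runs over the Lie monomials of degree $N$, that is, over all the ways of bracketing a word of $N$ letters. For two functions, Entov and Polterovich \cite{EP2} found that the maximum of a single double bracket is not lower semicontinuous, while $Q_3$ is, with rate $\epsilon^{1/3}$. They left open the case of higher brackets and the optimality of this rate. With Rosen \cite{EPR}, they then used symplectic integrators to bound $Q_N$ from below in terms of quasi-states. In a related direction, Humili\`ere \cite{Hum} proved that uniform limits of approximate representations of a Lie algebra are representations. To our knowledge, these results leave the semicontinuity of $Q_N$ open for every $N\geq4$.

We answer both questions. For every $N\geq 2$, every Poisson manifold and every compactly supported $F$, we prove (Theorem \ref{thm:main} and Corollary \ref{cor:QN}) that
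\[
\|F'-F\|\leq\epsilon\quad\Longrightarrow\quad Q_N(F')\geq Q_N(F)-C\,\epsilon^{\frac{2}{3N-3}}
\]
for small $\epsilon$, with $C$ independent of $F'$. For $N=2$ and $N=3$, these are the exponents of \cite{Buh} and \cite{EP2}. We also prove that the exponent $1/3$ cannot be improved on any symplectic manifold of dimension at least four (Theorem \ref{thm:sharp}).

The method shares a viewpoint with Cosserat's work \cite{Cos} on Poisson integrators. There, a numerical scheme is designed as a family of Lagrangian bisections of a symplectic groupoid. It is then exactly the flow of a time-dependent Hamiltonian, the \emph{variation function} of the family, and its error is read off this function. We use variation functions twice. First, we design a scheme for the flow of a bracket in the Lie group of a free nilpotent Lie algebra, where it is exact, and we transfer it to the given manifold. Its variation function is controlled by $Q_N$ alone. Second, we turn variation functions into a coordinate on a larger Poisson manifold. A gap between the values of two brackets then produces a displacement, which costs energy. This second step gives the constant $1$ in front of $Q_N(F)$, which is what semicontinuity requires. The first step is modelled on the estimate of \cite{EPR} for the flow of a sum, and the second extends the displacement argument of \cite{Buh}.

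Section \ref{sec:variation} relates variation functions to displacement. Section \ref{sec:integrators} builds the integrators and carries out their backward analysis. Section \ref{sec:rigidity} contains the rigidity theorem and the example showing optimality.

Throughout, $(M,\pi)$ is a Poisson manifold without boundary, not necessarily compact. We write $X_H=\{H,\cdot\}$ and denote the flow of this vector field by $\phi_H^t$, so that $\partial_t(f\circ\phi_H^t)=\{H,f\}\circ\phi_H^t$. For a tuple, $\|F\|=\max_i\|F_i\|$. Two topics are taken for granted:
\begin{enumerate}
\item symplectic leaves, for which see \cite{CFM}. Symplectic groupoids, treated in the same book, give an interpretation of the construction but are not needed to check the proofs;
\item the energy--capacity inequality \cite{LM}, stated as Theorem \ref{thm:LM}. It is our only input from symplectic topology.
\end{enumerate}

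\section{Variation functions and displacement}\label{sec:variation}

\subsection{Hamiltonian isotopies and their energy}

Let $P$ be a Poisson manifold. No support condition is imposed in this subsection.

\begin{definition}
A smooth family $(\psi_\tau)_{\tau\in[0,T]}$ of diffeomorphisms of $P$ with $\psi_0=\mathrm{id}$ is a \emph{Hamiltonian isotopy} with \emph{variation function} $h\in\mathcal C^\infty(P\times[0,T])$ if $\partial_\tau\psi_\tau=X_{h_\tau}\circ\psi_\tau$. The map $\psi_T$ is a \emph{Hamiltonian diffeomorphism}.
\end{definition}

The name is that of \cite{Cos}: when the isotopy is induced by an exact family of Lagrangian bisections, $dh_\tau$ is the normal variation of the family. Each $\psi_\tau$ is a Poisson map. Hence, for two isotopies with variation functions $h$ and $h'$, the isotopies $\psi_\tau\circ\psi'_\tau$ and $\psi_\tau^{-1}$ have variation functions
\begin{equation}\label{eq:product}
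h_\tau+h'_\tau\circ\psi_\tau^{-1}\qquad\text{and}\qquad-h_\tau\circ\psi_\tau .
\end{equation}

\begin{definition}
The \emph{energy} $E(\psi)\in[0,+\infty]$ of a Hamiltonian diffeomorphism is the infimum of $\int_0^T\|h_\tau\|\,d\tau$ over all Hamiltonian isotopies ending at $\psi$ and all their variation functions. We set $d(\psi,\psi')=E(\psi^{-1}\circ\psi')$.
\end{definition}

This is a version of Hofer's distance, and it has the usual properties.

\begin{lemma}\label{lem:hofer}
The function $d$ is a bi-invariant pseudo-distance, possibly infinite. In particular $d(\psi^{-1},\psi'^{-1})=d(\psi,\psi')$ and
\begin{equation}\label{eq:telescope}
d(\psi_1\circ\dots\circ\psi_n,\ \psi'_1\circ\dots\circ\psi'_n)\leq\sum_{j=1}^n d(\psi_j,\psi'_j).
\end{equation}
For two isotopies with variation functions $h$ and $h'$,
\begin{equation}\label{eq:compare}
d(\psi_T,\psi'_T)\leq\int_0^T\|h_\tau-h'_\tau\|\,d\tau .
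\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:product}, the energy is subadditive and invariant under inversion. Conjugation by a Poisson diffeomorphism $\chi$ replaces $h$ by $h\circ\chi^{-1}$, so it preserves the energy. This proves the first assertions. Finally, $\psi_\tau^{-1}\circ\psi'_\tau$ has variation function $(h'_\tau-h_\tau)\circ\psi_\tau$.
\end{proof}

A \emph{ball of capacity $c$} in a symplectic manifold is the image, under a symplectic embedding, of a closed standard ball of the same dimension and of radius $\sqrt{c/\pi}$.

\begin{theorem}[{\cite[Theorem 1.1]{LM}}]\label{thm:LM}
Let $B$ be a ball of capacity $c$ in any symplectic manifold. If the time-one map of a compactly supported Hamiltonian $(h_\tau)$ sends $B$ to a set disjoint from $B$, then
\[
\int_0^1(\max h_\tau-\min h_\tau)\,d\tau\geq c/2 .
\]
\end{theorem}

As in \cite{JM}, we carry this over to Poisson manifolds by restricting to a leaf.

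\begin{lemma}\label{lem:capacity}
Let $B$ be a ball of capacity $c$ in a symplectic leaf $S$ of $P$. If two Hamiltonian diffeomorphisms satisfy $\psi(B)\cap\psi'(B)=\emptyset$, then $c\leq4\,d(\psi,\psi')$.
\end{lemma}

\begin{proof}
Take an isotopy ending at $\psi^{-1}\circ\psi'$, parametrized by $[0,1]$, with variation function $h$. It restricts to a Hamiltonian isotopy of $S$, with Hamiltonian $h|_S$, along which $B$ sweeps out a compact subset of $S$. Multiply $h|_S$ by a compactly supported function $S\to[0,1]$ equal to $1$ near that subset. The new Hamiltonian still displaces $B$, and its oscillation at time $\tau$ is at most $2\|h_\tau\|$. Theorem \ref{thm:LM} gives $c/2\leq2\int_0^1\|h_\tau\|\,d\tau$.
\end{proof}

\subsection{The variation function as a coordinate}

For $t>0$, let
\[
\widehat M_t=M\times(t,2t)\times\R,
\]
with points $(x,\eta,y)$ and the product Poisson structure for which $\{\eta,y\}=1$. Its leaves are the sets $S\times(t,2t)\times\R$, for $S$ a leaf of $M$. If $H\in\Cc(M)$ and $k$ is a smooth function of $\eta$, the Hamiltonian $k(\eta)H$ has the complete flow
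\begin{equation}\label{eq:suspension}
\phi^s_{k(\eta)H}(x,\eta,y)=\big(\phi_H^{sk(\eta)}(x),\ \eta,\ y+s\,k'(\eta)H(x)\big).
\end{equation}
Thus $\phi^1_{\eta H}$ gathers the whole family $(\phi_H^\eta)_\eta$ into a single map, and adds to $y$ the variation function of this family. This is the classical suspension of an isotopy. It lets us compare values of functions by means of $d$.

\begin{lemma}\label{lem:reading}
Let $B$ be a ball of capacity $c$ in a leaf of $M$. If the leaf is a point, let $B$ be this point and let $c>0$ be arbitrary. Let $\Psi,\Psi'$ be Hamiltonian diffeomorphisms of $\widehat M_t$. Assume that, for some $\ell\in\R$ and $\delta>0$,
\[
y\circ\Psi-y\geq\ell+\delta\quad\text{and}\quad y\circ\Psi'-y\leq\ell\qquad\text{on }B\times(t,2t)\times\R .
\]
Then $\min(c,\,t\delta/2)\leq4\,d(\Psi,\Psi')$.
\end{lemma}

\begin{proof}
On the box $B\times(t,2t)\times(0,\delta)$ we have $y\circ\Psi>\ell+\delta>y\circ\Psi'$, so the two images of the box are disjoint. The rectangle $(t,2t)\times(0,\delta)$ contains a closed disc of area $t\delta/2$. The box therefore contains a ball of capacity $\min(c,t\delta/2)$ in a leaf of $\widehat M_t$, and Lemma \ref{lem:capacity} applies.
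\end{proof}

\section{Poisson integrators for Lie polynomials}\label{sec:integrators}

Fix $m\geq1$ and $N\geq2$. A \emph{Lie polynomial} $u$ is an element of the free Lie algebra on letters $Z_1,\dots,Z_m$, and $u(F)$ is the function obtained by substituting $F_i$ for $Z_i$. We look for an approximation of the flow of $u(F)$ that uses only the flows of the $F_i$, and whose error involves no bracket of degree greater than $N$.

\subsection{An exact scheme on the free nilpotent group}

Let $\g$ be the space of Lie polynomials of degree at most $N-1$, with the bracket obtained by discarding all terms of degree at least $N$. It is a finite-dimensional nilpotent Lie algebra. Let $\Gamma$ be its simply connected Lie group.

\begin{lemma}\label{lem:word}
Let $u\in\g$ be homogeneous of degree $a$. There are indices $i_1,\dots,i_L$ and real numbers $c_1,\dots,c_L$ such that, for all $\tau>0$,
\begin{equation}\label{eq:word}
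\exp(\tau^au)=\exp(c_L\tau Z_{i_L})\cdots\exp(c_1\tau Z_{i_1})\quad\text{in }\Gamma .
\end{equation}
They satisfy the following identity in $\g$:
\begin{equation}\label{eq:logder}
a\,u=\sum_{j=1}^Lc_j\,e^{-c_1\ad Z_{i_1}}\cdots e^{-c_{j-1}\ad Z_{i_{j-1}}}Z_{i_j}.
\end{equation}
\end{lemma}

\begin{proof}
Since the $Z_i$ generate $\g$, their one-parameter subgroups generate the connected group $\Gamma$. This gives \eqref{eq:word} for $\tau=1$. For general $\tau$, apply the automorphism of $\Gamma$ induced by $Z_i\mapsto\tau Z_i$. If $w_\tau$ denotes either side of \eqref{eq:word}, computing $w_\tau^{-1}\partial_\tau w_\tau$ at $\tau=1$ gives \eqref{eq:logder}.
\end{proof}

\begin{remark}
The symplectic groupoid of $\g^*$ is $T^*\Gamma\rightrightarrows\g^*$, and the cotangent fibres are Lagrangian bisections. Equation \eqref{eq:word} is an equality between two families of such bisections, and \eqref{eq:logder} is the equality of their variation functions, which are linear on $\g^*$. In the language of \cite{Cos}, this is a splitting scheme whose Magnus series is exactly $\tau^au$.
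\end{remark}

We fix one such factorization for each $u$ and transfer it to a Poisson manifold $P$.

\begin{definition}
A tuple $F\in\mathcal C^\infty(P)^m$ is \emph{admissible} if every homogeneous Lie polynomial in $F$ is bounded and has a complete Hamiltonian vector field. For such a tuple, the \emph{integrator of $u$} is the Hamiltonian isotopy
\[
S^F_\tau=\phi^{c_1\tau}_{F_{i_1}}\circ\dots\circ\phi^{c_L\tau}_{F_{i_L}} .
\]
\end{definition}

\begin{example}\label{ex:admissible}
Every $F\in\Cc(M)^m$ is admissible on $M$. If $k$ is a bounded smooth function of $\eta$, the tuple $k(\eta)F$ is admissible on $\widehat M_t$. This follows from \eqref{eq:suspension}, because $u(k(\eta)F)=k(\eta)^a\,u(F)$ for $u$ homogeneous of degree $a$.
\end{example}

\subsection{Backward analysis}

By \eqref{eq:product}, the integrator has variation function
\begin{equation}\label{eq:htau}
h^F_\tau=\sum_{j=1}^Lc_j\,F_{i_j}\circ\phi^{-c_{j-1}\tau}_{F_{i_{j-1}}}\circ\dots\circ\phi^{-c_1\tau}_{F_{i_1}} .
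\end{equation}
Its Taylor series in $\tau$ contains brackets of every degree, most of which we will be unable to bound. The next result replaces the series by an estimate that holds for all $\tau$.

\begin{theorem}\label{thm:backward}
Let $u$ be homogeneous of degree $a\leq N-1$. There is a constant $C$, depending only on $m$, $N$ and $u$, such that for every admissible tuple $F$ on any Poisson manifold and every $\tau>0$,
\begin{equation}\label{eq:backward}
\big\|h^F_\tau-a\tau^{a-1}u(F)\big\|\leq C\,\tau^{N-1}Q_N(F).
\end{equation}
Consequently, for every $\lambda>0$,
\begin{equation}\label{eq:onestep}
d\big(S^F_\lambda,\ \phi^{\lambda^a}_{u(F)}\big)\leq C\,\lambda^NQ_N(F).
\end{equation}
\end{theorem}

\begin{proof}
For $Y\in\g$, let $Y^{\mathrm{top}}$ be its component of degree $N-1$. By the definition of the bracket of $\g$,
\begin{equation}\label{eq:defect}
\{F_i,Y(F)\}-(\ad Z_i\,Y)(F)=\{F_i,Y^{\mathrm{top}}(F)\}.
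\end{equation}
The right-hand side is a linear combination of monomials of degree $N$ in $F$, with coefficients depending linearly on $Y$.

Fix $Y\in\g$, an index $i$ and $c\in\R$, and put $Y_s=e^{(c-s)\ad Z_i}Y$. By \eqref{eq:defect},
\[
\partial_s\big(Y_s(F)\circ\phi^s_{F_i}\big)=\{F_i,Y_s^{\mathrm{top}}(F)\}\circ\phi^s_{F_i}.
\]
Integrating from $0$ to $c$, we obtain
\begin{equation}\label{eq:transport}
\big\|Y(F)\circ\phi^c_{F_i}-(e^{c\ad Z_i}Y)(F)\big\|\leq C(Y,c)\,Q_N(F),
\end{equation}
where $C(Y,c)$ depends neither on $F$ nor on the manifold.

Now take $\tau=1$ in \eqref{eq:htau}. In the $j$-th term, apply \eqref{eq:transport} to the $j-1$ flows in turn, from left to right. An error made at one step is afterwards only composed with diffeomorphisms, which does not change its norm. So this term differs from the $j$-th term of \eqref{eq:logder}, evaluated on $F$, by at most a constant times $Q_N(F)$. Summing over $j$ gives
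\[
\|h^F_1-a\,u(F)\|\leq C\,Q_N(F).
\]
Apply this to the tuple $\tau F$. Since $h_1^{\tau F}=\tau h^F_\tau$, $u(\tau F)=\tau^au(F)$ and $Q_N(\tau F)=\tau^NQ_N(F)$, we get \eqref{eq:backward}.

The isotopy $\tau\mapsto\phi_{u(F)}^{\tau^a}$ has variation function $a\tau^{a-1}u(F)$. Hence \eqref{eq:onestep} follows from \eqref{eq:compare}.
\end{proof}

\subsection{Stability of the flow of a bracket}

Two uniformly close tuples have close integrators. Iterating the integrators with a suitable timestep shows that their brackets have close flows, although the brackets themselves need not be uniformly close.

\begin{proposition}\label{prop:stability}
Let $u$ be homogeneous of degree $a\leq N-1$, and let $\epsilon,Q>0$. Let $F,F'$ be admissible tuples with $\|F-F'\|\leq\epsilon$, $Q_N(F)\leq Q$ and $Q_N(F')\leq Q$. For every $T\geq(\epsilon/Q)^{a/(N-1)}$,
\[
d\big(\phi^T_{u(F)},\ \phi^T_{u(F')}\big)\leq C\,T\,\epsilon^{\frac{N-a}{N-1}}\,Q^{\frac{a-1}{N-1}},
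\]
where $C$ depends only on $m$, $N$ and $u$.
\end{proposition}

\begin{proof}
By \eqref{eq:telescope} and \eqref{eq:compare}, we have $d(S^F_\lambda,S^{F'}_\lambda)\leq\epsilon\lambda\sum_j|c_j|$. Together with \eqref{eq:onestep} for $F$ and for $F'$, this gives
\[
d\big(\phi^{\lambda^a}_{u(F)},\phi^{\lambda^a}_{u(F')}\big)\leq C\,(Q\lambda^N+\epsilon\lambda).
\]
Put $\lambda_0=(\epsilon/Q)^{1/(N-1)}$, $n=\lceil T\lambda_0^{-a}\rceil$ and $\lambda=(T/n)^{1/a}$. Then $\lambda\leq\lambda_0$ and $Q\lambda_0^N=\epsilon\lambda_0$. Also $n\leq2T\lambda_0^{-a}$, because $T\geq\lambda_0^a$. Taking $n$-th powers and using \eqref{eq:telescope}, we bound the distance at time $T$ by $4C\,T\epsilon\lambda_0^{1-a}$, which is the claim.
\end{proof}

\section{Rigidity of iterated brackets}\label{sec:rigidity}

\subsection{Main result and consequences}

A function in $\Cc(M)$ attains its maximum and its minimum, whether or not $M$ is compact.

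\begin{theorem}\label{thm:main}
Let $(M,\pi)$ be a Poisson manifold and $N\geq2$. Let $u,v$ be homogeneous Lie polynomials of degree at most $N-1$, and let $p=[u,v]$ in the free Lie algebra. For instance, $p$ may be any Lie monomial of degree $N$. Let $F\in\Cc(M)^m$, and let $Q>0$ satisfy $Q\geq Q_N(F)$.

There are $C,\epsilon_0>0$ such that, for all $0<\epsilon\leq\epsilon_0$ and all $F'\in\Cc(M)^m$ with $\|F'-F\|\leq\epsilon$ and $Q_N(F')\leq Q$,
\[
\max p(F')\ \geq\ \max p(F)-C\,\epsilon^{\frac{2}{3N-3}} .
\]
\end{theorem}

\begin{proof}
Set $t=\epsilon^{1/(3N-3)}$. The constants below, and the meaning of ``$t$ small'', do not depend on $F'$. Write $U=u(F)$, $V=v(F)$, $U'=u(F')$ and $V'=v(F')$. On $\widehat M_t$, consider
\[
\Psi=\phi^1_{\eta V}\circ\phi^t_U\circ(\phi^{1}_{\eta V})^{-1},\qquad
\Psi'=\phi^1_{\eta V'}\circ\phi^t_{U'}\circ(\phi^{1}_{\eta V'})^{-1}.
\]

\emph{Step 1: the two maps are close.} Let $a$ and $b$ be the degrees of $u$ and $v$. By Example \ref{ex:admissible}, the tuples $\widehat F=(\eta/t)^{1/b}F$ and $\widehat F'=(\eta/t)^{1/b}F'$ are admissible on $\widehat M_t$. Since $1<\eta/t<2$, they satisfy
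\[
\|\widehat F-\widehat F'\|\leq2\epsilon,\qquad Q_N(\widehat F)\leq2^NQ,\qquad Q_N(\widehat F')\leq2^NQ .
\]
Moreover $v(\widehat F)=\eta V/t$, so that $\phi^t_{v(\widehat F)}=\phi^1_{\eta V}$, and likewise for $\widehat F'$.

Apply Proposition \ref{prop:stability} on $\widehat M_t$ with $T=t$, once to $v,\widehat F,\widehat F'$ and once to $u,F,F'$. Its condition on $T$ holds for small $t$, because $\epsilon^{1/(N-1)}=t^3$. As $a,b\leq N-1$, both distances are at most a constant times $t\,\epsilon^{1/(N-1)}=t^4$. By Lemma \ref{lem:hofer},
\begin{equation}\label{eq:close}
d(\Psi,\Psi')\leq C_1t^4 .
\end{equation}

\emph{Step 2: they record the brackets.} Put $x_1=\phi_V^{-\eta}(x)$, so that $V(x_1)=V(x)$. By \eqref{eq:suspension}, at the point $(x,\eta,y)$,
\begin{equation}\label{eq:record}
y\circ\Psi-y=V\big(\phi^t_U(x_1)\big)-V(x_1)=\int_0^tp(F)\big(\phi_U^s(x_1)\big)\,ds .
\end{equation}
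The same formula holds for $\Psi'$. Hence, on the whole of $\widehat M_t$,
\begin{equation}\label{eq:upper}
y\circ\Psi'-y\leq t\max p(F').
\end{equation}

Let $x_0$ be a maximum point of $p(F)$. Fix a Darboux chart of its leaf centred at $x_0$, and let $B$ be the closed ball of radius $t$ in this chart. It has capacity $\pi t^2$. If the leaf is a point, take $B=\{x_0\}$. The vector fields $X_U$ and $X_V$ are compactly supported, and $\eta<2t$. So, for $x\in B$, the points $\phi^s_U(x_1)$ in \eqref{eq:record} lie at distance $O(t)$ from $x_0$, for a fixed Riemannian metric on $M$. Since $x_0$ is a critical point of $p(F)$, we get
\begin{equation}\label{eq:lower}
y\circ\Psi-y\geq t\,\big(\max p(F)-C_2t^2\big)\qquad\text{on }B\times(t,2t)\times\R .
\end{equation}

\emph{Step 3: comparison.} Let $\Delta=\max p(F)-\max p(F')-C_2t^2$. If $\Delta\leq0$, there is nothing to prove. Otherwise, \eqref{eq:upper} and \eqref{eq:lower} allow us to apply Lemma \ref{lem:reading} with $\delta=t\Delta$. With \eqref{eq:close}, it gives
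\[
\min\big(\pi t^2,\ t^2\Delta/2\big)\leq4C_1t^4 .
\]
For small $t$ we have $\pi t^2>4C_1t^4$, and therefore $\Delta\leq8C_1t^2$. Thus
\[
\max p(F)-\max p(F')\leq(8C_1+C_2)\,t^2. \qedhere
\]
\end{proof}

\begin{corollary}\label{cor:QN}
Let $N\geq2$. Let $\Phi$ be either $Q_N$ or a functional
\[
\Phi(F)=\sum_{p\in\mathcal P}\big(w_p^+\max p(F)-w_p^-\min p(F)\big),\qquad w_p^\pm>0,
\]
where $\mathcal P$ is a set of monomials spanning the homogeneous Lie polynomials of degree $N$. Then $\Phi$ is lower semicontinuous on $\Cc(M)^m$ for the uniform norm. More precisely, for every $F$ there is $C$ such that, for all small $\epsilon$,
\[
\inf_{\|F'-F\|\leq\epsilon}\Phi(F')\ \geq\ \Phi(F)-C\,\epsilon^{\frac{2}{3N-3}} .
\]
\end{corollary}

\begin{proof}
A bracket $\{U,V\}$ vanishes at a maximum point of $U$, so its maximum is nonnegative and its minimum is nonpositive. As $\mathcal P$ is a spanning set, it follows that $Q_N\leq C_0\Phi$ for some constant $C_0$. It is enough to consider tuples $F'$ with $\Phi(F')<\Phi(F)$. For these, $Q_N(F)$ and $Q_N(F')$ are both at most $C_0\Phi(F)$. Apply Theorem \ref{thm:main} to each monomial $p=[u,v]$ occurring in $\Phi$, and to $-p=[v,u]$.
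\end{proof}

In degree less than $N$, rigidity holds for all homogeneous Lie polynomials, and it is local.

\begin{proposition}\label{prop:local}
Let $F^k,F\in\Cc(M)^m$ be such that $\|F^k-F\|\to0$ and $\sup_kQ_N(F^k)<\infty$. For every homogeneous Lie polynomial $u$ of degree $a\leq N-1$ and every nonempty open set $O\subset M$,
\[
\sup_Ou(F)\leq\liminf_{k\to\infty}\ \sup_Ou(F^k).
\]
In particular, if $u(F^k)$ converges uniformly on $O$, its limit there is $u(F)$.
\end{proposition}

\begin{proof}
Suppose not. Then there are $x_0\in O$, $\ell\in\R$ and $\delta>0$ such that $u(F)(x_0)>\ell+\delta$, while $u(F^k)\leq\ell$ on $O$ along a subsequence. In the leaf of $x_0$, choose a ball $B\subset O$ on which $u(F)\geq\ell+\delta$. By \eqref{eq:suspension} and Lemma \ref{lem:reading} with $t=1$, the distance between $\phi^1_{\eta u(F)}$ and $\phi^1_{\eta u(F^k)}$ is bounded away from zero along the subsequence. But this distance tends to zero, by Proposition \ref{prop:stability} applied to $\eta^{1/a}F$ and $\eta^{1/a}F^k$ on $\widehat M_1$ with $T=1$. This contradiction proves the inequality.

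For the last assertion, apply the inequality to $u$ and $-u$ on small open subsets of $O$.
\end{proof}

\begin{example}\label{ex:polterovich}
Proposition \ref{prop:local} fails for $a=N=2$, by an example of Polterovich (see \cite{Hum}). On the cylinder $\R\times S^1$ with $\{x,y\}=1$, take $\chi\in\Cc(\R)$. The functions $k^{-1/2}\chi(x)\cos ky$ and $k^{-1/2}\chi(x)\sin ky$ tend uniformly to zero, but their bracket is $\chi\chi'$ for every $k$.
\end{example}

\subsection{Optimality for the double bracket}

For two functions, the nonzero monomials of degree $3$ are, up to sign,
\[
p(F,G)=\{F,\{F,G\}\}\qquad\text{and}\qquad q(F,G)=\{G,\{F,G\}\}.
\]
We lower the maximum of $p$ by a modulated version of Example \ref{ex:polterovich}. A fast oscillation of $F$ interacts with the oscillation that it creates in $\{F,G\}$, and leaves a non-oscillating term in $p$.

\begin{theorem}\label{thm:sharp}
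On every symplectic manifold $M$ of dimension at least four, there are $F,G\in\Cc(M)$ and $c>0$ with the following property. For all small $\epsilon$, there is $F'\in\Cc(M)$ with $\|F'-F\|\leq\epsilon$ such that
\[
\|p(F',G)\|=\max p(F',G)\leq\max p(F,G)-c\,\epsilon^{1/3},
\]
while $\min p$, $\max q$ and $\min q$ take the same values at $(F',G)$ and at $(F,G)$. Hence, for $N=3$, the exponent in Theorem \ref{thm:main} and Corollary \ref{cor:QN} is optimal.
\end{theorem}

\begin{proof}
We work in a Darboux chart centred at $0$, with $\{x_j,y_j\}=1$. Write $\partial_j=\partial/\partial y_j$, let $z$ stand for all the coordinates other than $y_1$, and let $r^2=y_1^2+|z|^2$.

\emph{Step 1: the pair $(F,G)$.} Choose functions $\gamma(y_1)$ and $\kappa(z)$ with small compact supports, such that:
\begin{itemize}
\item $\gamma=y_1^2/2-y_1^4/12$ near $0$, and $|\gamma''|<1$ for $y_1\neq0$;
\item $\kappa=1-|z|^2$ near $0$, and $0\leq\kappa<1$ for $z\neq0$.
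\end{itemize}
To obtain $\gamma$, take $\gamma''$ even, equal to $1-y_1^2$ on a very short interval and then cut off, and cancel its moments of order $0$ and $1$ on the half-line by small bumps.

Let $\chi$ be a cut-off function supported in the chart and equal to $1$ near the support of $\gamma\kappa$, and fix $K>\|\partial_1^2(y_1\chi)\|$. Set
\[
G=y_1\chi+K\gamma(y_1)\kappa(z),
\]
and let $F\in\Cc(M)$ be equal to $x_1$ near the support of $\chi$. Write $H=\{F,G\}=\partial_1G$, and abbreviate $p=p(F,G)=\partial_1^2G$ and $q=q(F,G)$. The function $|p|$ attains its maximum $K$ only at $0$. Near $0$,
\begin{equation}\label{eq:model}
p\leq K-\tfrac K2r^2,\quad H=1+O(r),\quad\partial_2G=O(r^3),\quad|\partial_2H|+|\partial_2^2G|=O(r^2).
\end{equation}

At $0$, both $dG$ and $dH$ are multiples of $dy_1$, so $q(0)=0$. The function $q$ is not identically zero. Otherwise $H$ would be constant along the flow of $G$, and $F(\phi^s_G(0))=-s$ would be unbounded. Since $p$ and $q$ are brackets of compactly supported functions, they have zero integral. Therefore $\min p<0$ and $\min q<0<\max q$.

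\emph{Step 2: the perturbation.} Fix a smooth function $A$, supported in the open unit ball and equal to $1-y_2$ on the ball of radius $1/2$. Let $\nu,\mu\in(0,1]$ and $\Lambda\geq1$ be constants to be chosen. For small $t>0$, put
\[
\sigma=\mu t^3,\qquad e=\Lambda t^6,\qquad\rho=A(\,\cdot\,/t),\qquad\Theta=\frac{\sigma x_1+\nu x_2}{e},
\]
and
\[
F'=F+e\,\rho\cos\Theta .
\]
Nothing changes outside the ball $r\leq t$, on which we now work. Below, $C$ denotes constants depending only on $F$, $G$ and $A$, whereas $O(\cdot)$ may also depend on $\nu,\mu,\Lambda$.

Let $D=\sigma\partial_1+\nu\partial_2$. For any function $f$, we have $e\{\Theta,f\}=Df$ and
\begin{equation}\label{eq:Fprime}
\{F',f\}=\partial_1f-\rho\sin\Theta\,Df+e\cos\Theta\,\{\rho,f\}.
\end{equation}
Set $W=DG=\sigma H+\nu\partial_2G$ and $\beta=\{\rho,G\}$. Then
\[
H':=\{F',G\}=H-\rho W\sin\Theta+e\beta\cos\Theta .
\]
By \eqref{eq:model},
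\begin{equation}\label{eq:W}
|W-\sigma|\leq C\nu r^3+O(t^4),\qquad|DH|+|DW|\leq C\nu r^2+O(t^3).
\end{equation}
Moreover, $\nabla\rho$ and $\beta$ are $O(t^{-1})$, $\nabla\beta$ is $O(t^{-2})$, and $\nabla(\rho W)$ is $O(t^2)$.

\emph{Step 3: the new double brackets.} We apply \eqref{eq:Fprime} to $f=H'$. Using $\partial_1\Theta=D\Theta=0$, $\partial_1W=DH$ and $e\{\rho,\Theta\}=-D\rho$, its three terms are
\begin{align*}
\partial_1H'&=p-(W\partial_1\rho+\rho\,DH)\sin\Theta+O(t^4),\\
-\rho\sin\Theta\,DH'&=-\rho\,DH\sin\Theta+(\rho W\,D\rho+\rho^2DW)\sin^2\Theta+O(t^4),\\
e\cos\Theta\,\{\rho,H'\}&=\rho W\,D\rho\,\cos^2\Theta+O(t^4).
\end{align*}
Their sum $p'=p(F',G)$ is
\[
p'=p+\rho W\,D\rho-(W\partial_1\rho+2\rho\,DH)\sin\Theta+\rho^2DW\sin^2\Theta+O(t^4).
\]
Now use \eqref{eq:model}, \eqref{eq:W}, the inequality $r\leq t$, and $D\rho=\nu\,\partial_2\rho+O(t^2)$. We find $p'=p+O(t^2)$ and
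\begin{equation}\label{eq:pprime}
p'\leq K-\tfrac K2r^2+C\nu r^2+\mu t^2\big(\nu A\,\partial_2A+|\partial_1A|\big)(\,\cdot\,/t)+O(t^3).
\end{equation}
Similarly, since $e\{G,\Theta\}=-W$, the function $q'=q(F',G)=\{G,H'\}$ is
\begin{equation}\label{eq:qprime}
q'=q+e^{-1}\rho W^2\cos\Theta+O(t^2).
\end{equation}

\emph{Step 4: choice of the constants.} First choose $\nu$ so that $C\nu\leq K/4$ in \eqref{eq:pprime}. For $r\leq t/2$, we have $\partial_1A=0$ and $A\,\partial_2A\leq-1/2$ at the rescaled point, so
\[
p'\leq K-\tfrac12\mu\nu t^2+O(t^3).
\]
For $t/2\leq r\leq t$, we have
\[
p'\leq K-\tfrac K{16}t^2+C\mu t^2+O(t^3),
\]
and we choose $\mu$ so that $C\mu\leq K/32$. For $r\geq t$ and outside the chart, $p'=p\leq K-Kt^2/2$ once $t$ is small. Altogether, $\max p'\leq K-c't^2$ for some $c'>0$.

On the ball $r\leq t$, we have $p'=K+O(t^2)>0$. Hence $\min p'=\min p>-K$, and $\|p'\|=\max p'$ for small $t$.

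Finally, \eqref{eq:W} gives $|W|\leq Ct^3+O(t^4)$. So \eqref{eq:qprime} and $q(0)=0$ give $|q'|\leq C/\Lambda+O(t)$ on the ball. Choose $\Lambda$ so that $C/\Lambda<\min(\max q,-\min q)$. For small $t$, the extreme values of both $q$ and $q'$ are then attained outside the ball, so they coincide.

Since $\|F'-F\|\leq\Lambda\|A\|\,t^6$, it remains to take $t=(\epsilon/\Lambda\|A\|)^{1/6}$.
\end{proof}

\section*{Conclusion}

A bound on the brackets of degree $N$ controls the variation function of a splitting scheme for any bracket of lower degree. The flows of these lower brackets therefore depend continuously, in energy, on the uniform norm of the functions. Turning variation functions into a coordinate converts this continuity into the lower semicontinuity of every Lie monomial of degree $N$ on sets where $Q_N$ is bounded, and hence into that of $Q_N$ itself, on any Poisson manifold.

The exponent $2/(3N-3)$ is optimal for $N=2$ by \cite{Buh}, and for $N=3$ in dimension at least four by Theorem \ref{thm:sharp}. We have not decided whether it is optimal for $N\geq4$, or for $N=3$ on surfaces. Theorem \ref{thm:main} also does not cover Lie polynomials of degree $N$ that are not of the form $[u,v]$. Lastly, it assumes two-sided bounds on the brackets, whereas one-sided bounds suffice for the double bracket \cite{EP2}.

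\end{document}
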